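# Global marked length spectrum rigidity for pinched metrics and for generic metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Burns–Katok conjecture in every dimension $n$ in two cases: when one of the two metrics has curvature in $[-1-\frac1n,-1]$, and when one of them is generic. We also prove, with no pinching or bunching hypothesis, that the marked length spectrum determines the volume, and that every topological conjugacy between contact Anosov flows is smooth. Finally, we prove local rigidity in the bi-Lipschitz topology for all finite-volume manifolds of pinched negative curvature.

## 1. Introduction

Fix $n\ge2$. Let $\mathcal N$ be the class of complete connected Riemannian $n$-manifolds of finite volume whose sectional curvature $K$ lies between two negative constants. If $M$ has universal cover $X$ and fundamental group $\Gamma$, its *marked length spectrum* is
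$$\ell_M(\gamma)=\inf_{x\in X}d(x,\gamma x),\qquad\gamma\in\Gamma .$$
When we compare $M$ and $M'$, an identification of their fundamental groups is given, and isometries are required to induce it. Call $M\in\mathcal N$ **rigid** if every $M'\in\mathcal N$ with $\ell_{M'}=\ell_M$ is isometric to $M$. The Burns–Katok conjecture [BK] states that every closed $M\in\mathcal N$ is rigid.

### Previous results

*Global rigidity.* Surfaces are rigid by Otal [O1] and Croke [Cr]; see [Cao, GLP] for extensions. Katok [Ka] treated conformal metrics. Locally symmetric spaces are rigid by Hamenstädt [H2] and Besson–Courtois–Gallot [BCG]; see [PS] for cusped hyperbolic manifolds. To my knowledge, no other metric of dimension $n\ge3$ was known to be rigid.

*Local rigidity.* Guillarmou and Lefeuvre [GL] proved the conjecture for metrics that are close in $C^N$, with $N$ large; see also [GKL]. Guedes Bonthonneau and Lefeuvre [BL] extended this to manifolds with exactly hyperbolic cusps, for perturbations that are small in $C^{3+\varepsilon}$ and decay in the cusps.

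*Volume.* Hamenstädt [H2] showed that $\ell_M$ determines the volume when the Anosov splitting of $M$ is $C^1$. Croke, Dairbekov and Sharafutdinov [CDS] conjectured that $\ell_{M'}\ge\ell_M$ implies $\operatorname{Vol}M'\ge\operatorname{Vol}M$. This was known for surfaces and conformal metrics [CD, CoS], for locally symmetric $M$ [BCG], and locally [GL].

*Conjugacies.* Topological conjugacies of contact Anosov flows are smooth in dimension three, a result going back to Feldman–Ornstein [FO]. In higher dimensions, they are $C^2$ if both splittings are $C^1$ (Hamenstädt [H1]). They are $C^\infty$ if both flows are conformally $2$-pinched (Gogolev–Rodriguez Hertz [GR1, GR2]).

### New results

**Theorem A.** *Let $M\in\mathcal N$ satisfy $-1-\frac1n\le K\le-1$.*

1. *$M$ is rigid.*
2. *Suppose $M$ is closed. Let $M'$ be a closed aspherical Riemannian $n$-manifold, of arbitrary curvature, with $\ell_{M'}\ge\ell_M$. Then $\operatorname{Vol}M'\ge\operatorname{Vol}M$, with equality only if $M'$ is isometric to $M$.*

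This applies, for example, to Gromov–Thurston manifolds [GT], which carry no hyperbolic metric.

**Theorem B.** *On any closed manifold, the rigid metrics form a residual subset of the space of negatively curved metrics with the $C^\infty$ topology.*

In Theorems A(1) and B, the competitor $M'$ is an arbitrary member of $\mathcal N$.

**Theorem C.**

1. *If $M,M'\in\mathcal N$ and $\ell_M=\ell_{M'}$, then their geodesic flows are conjugate by a homeomorphism preserving Liouville measure. In particular $\operatorname{Vol}M=\operatorname{Vol}M'$.*
2. *Let $(N_1,\alpha_1)$ and $(N_2,\alpha_2)$ be closed smooth contact manifolds with Anosov Reeb flows. Every homeomorphism $H$ with $H\varphi_1^t=\varphi_2^tH$ is a $C^\infty$ diffeomorphism, and $H^*\alpha_2=\alpha_1$.*

**Theorem D.** *For each $b\ge1$ there is $\varepsilon=\varepsilon(n,b)>0$ with the following property. Let $g,g'$ be complete finite-volume metrics on an $n$-manifold, both with $-b^2\le K\le-1$. If they are $(1+\varepsilon)$-bi-Lipschitz and have the same marked length spectrum, then they are isometric.*

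The proof of Theorem D works for $C^3$ metrics. It therefore contains the rigidity theorem of [BL], and removes its hypotheses on the shape of the cusps, on decay, and on closeness of derivatives.

The full Burns–Katok conjecture is not proved here.

### Methods

For Theorems A and D we follow the strategy of [BCG] and Burago–Ivanov [BI]: map $X'$ into a function space and project to $X$ without increasing volume. The projection is new. It is an analogue of the Steiner point of a convex body (§3).

For Theorem C we show that the graph of the conjugacy has a generating function squeezed between two smooth families (§4). This is a relative of Minty's trick in optimal transport [MPW]. Regularity then follows from an iteration in the spirit of Journé [J].

Theorem B combines Theorem C with the microlocal estimates of [Gu, GL] (§6).

## 2. Standard preliminaries

We write $(X,d)$ and $(X',d')$ for the universal covers of $M$ and $M'$, and fix base points $o,o'$.

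Suppose $K\le-1$ on $X$. Then $d(\exp_yZ,\exp_yW)$ is at least the corresponding distance in $\mathbb H^n$. In particular, if the triangle $yqz$ has a right angle at $q$, then
$$d(y,z)\ge d(q,z)+\log\cosh d(y,q).\tag{2.1}$$
The Gromov product $(p|q)_x$ extends continuously to $\overline X=X\cup\partial X$, and $e^{-(p|q)_x}$ satisfies the triangle inequality [NS].

Busemann functions are taken with arbitrary additive constants. If $\beta_1,\beta_2$ are centred at distinct points $\xi_1,\xi_2\in\partial X$, then
$$2(\xi_1|\xi_2)_x=\beta_1(x)+\beta_2(x)-\min(\beta_1+\beta_2).\tag{2.2}$$

The next two lemmas are well known (compare [AMS], and [O2, Bi]). We recall the arguments to show that cusps cause no difficulty.

**Lemma 2.1.** *If $M\in\mathcal N$, $M'$ is any Riemannian manifold, and $\ell_{M'}\ge\ell_M$, then $d(o,\gamma o)\le d'(o',\gamma o')+C$ for all $\gamma\in\Gamma$.*

*Proof.* By Gromov hyperbolicity, $\ell_M(\eta)\ge d(o,\eta o)-2(\eta o|\eta^{-1}o)_o-C$ for all $\eta\in\Gamma$.

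The group $\Gamma$ fixes no point of $\overline X$. So for each $(p,q)\in\overline X^2$ there is $s\in\Gamma$ such that $(\,\cdot\,|s^{-1}\cdot\,)_o$ is bounded near $(p,q)$. By compactness, finitely many $s$ suffice. Taking $(p,q)=(\gamma o,\gamma^{-1}o)$ and $\eta=\gamma s$ gives
$$d(o,\gamma o)\le\ell_M(\gamma s)+C\le\ell_{M'}(\gamma s)+C\le d'(o',\gamma o')+C'.\qquad\square$$

**Lemma 2.2.** *If $M,M'\in\mathcal N$ and $\ell_M=\ell_{M'}$, there is an equivariant homeomorphism $\beta\mapsto\beta'$ between their spaces of Busemann functions. It commutes with adding constants, and $\min(\beta_1+\beta_2)=\min(\beta_1'+\beta_2')$ whenever the centres are distinct.*

*Proof.* By Lemma 2.1, the map $\gamma o\mapsto\gamma o'$ changes Gromov products by a bounded amount. It therefore extends to a homeomorphism of the limit sets $\partial X\to\partial X'$, by which we identify them.

For hyperbolic elements $\gamma,\eta$ with four distinct fixed points, Otal's formula says that $\ell_M(\gamma^k\eta^k)-\ell_M(\gamma^k)-\ell_M(\eta^k)$ converges to
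$$2\big[(\gamma^+|\gamma^-)_o+(\eta^+|\eta^-)_o-(\gamma^+|\eta^-)_o-(\eta^+|\gamma^-)_o\big].$$
Pairs of fixed points are dense in $(\partial X)^2$, so all such cross ratios agree for $X$ and $X'$. Hence
$$2(\xi_1|\xi_2)_o-2(\xi_1|\xi_2)'_{o'}=D(\xi_1)+D(\xi_2)$$
for a unique continuous function $D$. For $\beta$ centred at $\xi$, let $\beta'$ be centred at $\xi$ with $\beta'(o')=\beta(o)-D(\xi)$. By (2.2), minima are preserved. This property determines the correspondence, so it is equivariant. $\square$

A unit vector determines two Busemann functions $(\beta_+,\beta_-)$, centred at its endpoints and vanishing at its footpoint. This identifies $SX$ with the set of pairs satisfying $\min(\beta_++\beta_-)=0$. The geodesic flow becomes $(\beta_++t,\beta_--t)$, and the strong stable and unstable leaves are obtained by fixing $\beta_+$ or $\beta_-$. Thus Lemma 2.2 gives an equivariant conjugacy
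$$H:SX\to SX',\qquad(\beta_+,\beta_-)\mapsto(\beta'_+,\beta'_-),\tag{2.3}$$
which preserves both foliations. Their leaves are $C^1$ Legendrian submanifolds, with continuous and transverse tangent bundles [HI].

## 3. A Steiner point in negative curvature

In this section $X$ is a Hadamard $n$-manifold with $-b^2\le K\le-1$. The measure $dw$ is the uniform probability measure on a unit sphere.

For $m>0$, call a continuous function $F:X\to\mathbb R$ an **$m$-cone** with centre $c$ if $F-d(c,\cdot)$ takes its values in an interval of length $m$. Define $R,\rho,\Lambda,\theta$ by
$$\sinh R=\sqrt n\,\sinh m,\quad \cosh\rho=e^{2R+m},\quad\Lambda=\cosh(b\rho)-1,\quad\theta=\frac{(b^2-1)^2}{16}.$$

**Proposition 3.1.** *Assume that*
$$n\,\theta(1+\theta)\Lambda<1.\tag{3.1}$$
*Then one can assign to each $m$-cone $F$ a point $\operatorname{St}(F)$ within distance $R$ of its centre, equivariantly under isometries of $X$, so that the following holds.*

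*Let $X'$ be a Riemannian $n$-manifold, and let $(F_x)_{x\in X'}$ be $m$-cones with $\sup|F_x-F_{x'}|\le d'(x,x')$. Then $\psi(x)=\operatorname{St}(F_x)$ is Lipschitz. Wherever it is differentiable, $|\det d\psi|\le1$, with equality only if $d\psi$ is a linear isometry.*

### Construction

For $(y,w)\in SX$, let $\Sigma(y,w)=\exp_y(w^\perp)$. Let $a(y,w;z)$ be the signed distance from $z$ to $\Sigma(y,w)$, taken positive when $\langle\exp_y^{-1}z,w\rangle<0$. It is $1$-Lipschitz in $z$ and locally Lipschitz in $(y,w)$. Put
$$u_F(y,w)=\sup_{z\in X}\big(a(y,w;z)-F(z)\big),\qquad V_F(y)=n\int_{S_yX}u_F(y,w)\,w\,dw .$$
We will show that $V_F$ has a unique zero, and we define $\operatorname{St}(F)$ to be that zero.

Adding a constant to $F$ does not change $V_F$. When estimating a single $F$ we may thus assume $d(c,\cdot)-m\le F\le d(c,\cdot)$. Then
$$a(y,w;c)\le u_F(y,w)\le a(y,w;c)+m.\tag{3.2}$$

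Let $\nabla^h$ denote the gradient in $y$, with $w$ moved by parallel transport. For a unit vector $w$, consider the compact convex set
$$C_w=\{(1+\sigma)w+k:\ 0\le\sigma\le\Lambda,\ k\perp w,\ |k|^2\le4\theta\sigma^2\}.$$

**Lemma 3.2.** *Fix $z$. At almost every $(y,w)$ satisfying*
$$a(y,w;z)>d(y,z)-\log\cosh\rho,\tag{3.3}$$
*the full gradient of $a(\cdot,\cdot\,;z)$ is bounded by a constant $C(b,\rho)$, and $\nabla^ha\in C_w$.*

*Proof.* We may assume that $a$ is nonzero and differentiable at $(y,w)$. Let $q=\exp_yZ$, with $Z\perp w$, be a point of $\Sigma(y,w)$ nearest to $z$. The segment $yq$ lies in $\Sigma$, so (2.1) and (3.3) give $s:=|Z|<\rho$.

Let $D=d_Z\exp_y$. The unit normal to $\Sigma$ at $q$ pointing to the side $a<0$ is
$$\nu=\mu\,(D^{*})^{-1}w,\qquad \mu=|(D^*)^{-1}w|^{-1}.$$
By Rauch's theorem, $1\le\mu\le\sinh(bs)/(bs)$.

Vary $(y,w)$, carry $Z$ along by linear isometries that also carry $w$, and let $q_t=\exp_{y_t}Z_t$. Then $|a(y_t,w_t;z)|\le d(z,q_t)$, with equality at $t=0$. Hence $\dot a=\langle\dot q,\nu\rangle$. Jacobi field comparison now bounds the full gradient.

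Suppose that $\dot y=e$ and that $w_t,Z_t$ are parallel. Then $\dot q=J(1)$, where $J$ is the Jacobi field along $\tau\mapsto\exp_y\tau Z$ with $J(0)=e$ and $J'(0)=0$. Let $A$ be the Hessian of $\frac12d(\cdot,q)^2$ at $y$. The Jacobi field with initial data $(e,-Ae)$ vanishes at $\tau=1$. Subtracting it gives $J(1)=DAe$. Therefore
$$\nabla^ha=\mu Aw.\tag{3.4}$$

The operator $A$ preserves $Z^\perp$, which contains $w$. Its spectrum there lies in $[h(s),h(bs)]$, where $h(s)=s\coth s$. The function
$$\frac{h(s)-1}{s^2}=\sum_{j\ge1}\frac2{s^2+\pi^2j^2}$$
is decreasing, so $h(bs)-1\le b^2(h(s)-1)$. Since $\mu\ge1$, the spectrum of $\mu A-I$ on $Z^\perp$ lies in $[t,b^2t]$, where $t=\mu h(s)-1\ge0$.

Write $(\mu A-I)w=\sigma w+k$ with $k\perp w$. Then $\sigma\ge t$ and $|k|\le\frac12(b^2-1)t$, so $|k|^2\le4\theta\sigma^2$. Finally, $\sigma\le\mu h(bs)-1\le\cosh(bs)-1\le\Lambda$. $\square$

**Lemma 3.3.** *The function $u_F$ is continuous. Over the open ball $B(c,R)$ it is Lipschitz, with a constant depending only on $b$ and $\rho$, and $\nabla^hu_F\in C_w$ almost everywhere.*

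*Proof.* Put $\tilde a=\max\{a,\ d(y,z)-\log\cosh\rho\}$. By Lemma 3.2, $\tilde a$ is Lipschitz in $(y,w)$, uniformly in $z$. By (3.2), $u_F\ge-d(y,c)$. Hence, for all $z$,
$$d(y,z)-\log\cosh\rho-F(z)\le d(y,c)-2R\le u_F(y,w)-2\big(R-d(y,c)\big).\tag{3.5}$$
So over $B(c,R)$ we have $u_F=\sup_z(\tilde a-F)$, which is Lipschitz. The same argument with larger $R$ and $\rho$ gives continuity everywhere.

Take a dense sequence $(z_i)$ and let $u_j=\max_{i\le j}(\tilde a(\cdot\,;z_i)-F(z_i))$. Then $u_j\to u_F$ locally uniformly over the ball. On any compact set and for large $j$, (3.5) shows that each $z_i$ attaining the maximum satisfies (3.3). Thus $\nabla^hu_j\in C_w$ almost everywhere on that set. This closed convex condition passes to weak limits. $\square$

**Lemma 3.4.** *Let $\zeta(w)\in C_w$ be measurable in $w$, and let $Be=n\int\langle\zeta(w),e\rangle w\,dw$. Then $\langle Be,e\rangle\ge\lambda|e|^2$, where $\lambda=1-n\theta\Lambda>0$. Moreover $\det B\ge1$, with equality only if $B=I$.*

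*Proof.* Write $\zeta=(1+\sigma)w+k$ and $T=n\int\sigma\,dw\le n\Lambda$. The symmetric part of $B$ is $I+E$, where $\operatorname{tr}E=T$ and
$$\langle Ee,e\rangle=n\int\big(\sigma\langle w,e\rangle^2+\langle k,e\rangle\langle w,e\rangle\big)dw\ge-n\int_{\{\sigma>0\}}\frac{\langle k,e\rangle^2}{4\sigma}\,dw .$$
Let $T_-$ be the sum of the absolute values of the negative eigenvalues of $E$. Summing over the corresponding eigenvectors gives $T_-\le\theta T\le n\theta\Lambda<1$. This proves the first claim.

Adding a skew matrix to a positive definite one does not decrease the determinant. Hence
$$\det B\ge\det(I+E)\ge(1+T+T_-)(1-T_-)\ge1+T\big(1-\theta(1+\theta)T\big).$$
By (3.1) this exceeds $1$ unless $T=0$. If $T=0$, then $\zeta=w$ almost everywhere and $B=I$. $\square$

### Proof of Proposition 3.1

*Existence and uniqueness of the zero.* Let $r=d(y,c)$ and $e=\nabla d(c,\cdot)(y)$. The number $a(y,w;c)$ has the sign of $w_e=\langle w,e\rangle$. By comparison with $\mathbb H^n$, its modulus is at least $\operatorname{arsinh}(|w_e|\sinh r)$. So (3.2) gives
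$$\langle V_F(y),e\rangle\ge n\int|w_e|\Big(\operatorname{arsinh}(|w_e|\sinh r)-\frac m2\Big)dw.\tag{3.6}$$
For the probability measure proportional to $|w_e|\,dw$, the set $\{|w_e|\ge n^{-1/2}\}$ has measure $(1-\frac1n)^{(n-1)/2}>\frac12$. Hence the right side of (3.6) is positive at $r=R$. It is increasing and continuous in $r$, so it is positive for all $r\ge R'$, for some $R'=R'(n,m)<R$.

Thus $V_F$ has a zero in $B(c,R')$ and none outside. By Lemmas 3.3 and 3.4, $\langle V_F,\dot\gamma\rangle$ increases at rate at least $\lambda$ along almost every unit-speed geodesic in $B(c,R)$. By continuity it does so along all of them. So the zero is unique.

*The Lipschitz bound.* On the sphere of radius $r<R-R'$ about $\psi(x)$, the outward component of $V_{F_x}$ is at least $\lambda r$. Also $|V_{F_x}-V_{F_{x'}}|\le n\,d'(x,x')$. So $V_{F_{x'}}$ has its zero inside this sphere whenever $\lambda r>n\,d'(x,x')$. Hence $\psi$ is $(n/\lambda)$-Lipschitz.

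*The Jacobian.* Let $\psi$ be differentiable at $x_0$, with differential $L$. Use normal coordinates at $x_0$ and at $y_0=\psi(x_0)$, and trivialize $TX$ by radial parallel transport from $y_0$. The function $U(x,y,w)=u_{F_x}(y,w)$ is Lipschitz for $(x,y)$ near $(0,0)$. Almost everywhere, as $(x,y)\to(0,0)$,
$$|\partial_xU|\le1+o(1),\qquad\operatorname{dist}(\partial_yU,C_w)=o(1).$$
Let $p_r(w)$ and $\zeta_r(w)$ be the averages of $\partial_xU$ and $\partial_yU$ over
$$\Omega_r=\{(x,Lx+\eta):\ x\in[-r,r]^n,\ |\eta|\le r^2\}.$$
Along a sequence $r\to0$ they have weak limits $p,\zeta$ with $|p|\le1$ and $\zeta(w)\in C_w$.

The Lipschitz map $V(x,y)=V_{F_x}(y)$ vanishes on the graph of $\psi$, so it is $o(r)$ on $\Omega_r$. By the fundamental theorem of calculus, the average over $\Omega_r$ of the $x$-derivative of $V(x,Lx+\eta)$ tends to zero. In the limit,
$$P+BL=0,\qquad\text{where } Pe=n\int\langle p(w),e\rangle w\,dw$$
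and $B$ is as in Lemma 3.4.

The functions $\sqrt n\,w_i$ are orthonormal, so Bessel's inequality gives $\|P\|_{HS}^2\le n\int|p|^2dw\le n$. Hence $|\det P|\le1$, with equality only if $P$ is orthogonal. Since $L=-B^{-1}P$, Lemma 3.4 finishes the proof. $\square$

We will combine this with a standard lemma (compare [BCG, Appendix C]).

**Lemma 3.5.** *Let $\psi:M'\to M$ be a surjective Lipschitz map of connected Riemannian $n$-manifolds whose differential is as in Proposition 3.1. Then $\operatorname{Vol}M\le\operatorname{Vol}M'$. If the volumes are equal and finite, then $\psi$ is an isometry.*

*Proof.* The inequality follows from the area formula. In the equality case, $d\psi$ is isometric almost everywhere and almost every point has one preimage. So $\psi$ is $1$-Lipschitz and preserves the volume of every Borel set.

Two disjoint $r$-balls about $x$ and $x'$ map into one ball of radius $r+d(\psi x,\psi x')$. Comparing volumes for small $r$ shows that $\psi$ is injective. Taking $r=d'(x,x')/2$ shows that it is locally bi-Lipschitz. Its inverse then has isometric differential almost everywhere, and is also $1$-Lipschitz. $\square$

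## 4. Conjugacies of contact flows: proof of Theorem C

Let $(N_i,\alpha_i)$, $i=1,2$, be contact manifolds of dimension $2m+1$. Suppose each carries two continuous Reeb-invariant foliations $W^u,W^s$ with $C^1$ Legendrian leaves, whose tangent bundles are continuous and satisfy $\ker\alpha_i=E^u\oplus E^s$. Let $H$ be a homeomorphism that conjugates the Reeb flows and carries local leaves of each foliation into local leaves of the corresponding one.

**Proposition 4.1.**

1. *$H$ preserves contact volume.*
2. *Suppose that the leaves are smooth, with locally uniform bounds on all derivatives, and that $E^u,E^s$ are Hölder continuous. Then the graph of $H$ is a smooth submanifold of $N_1\times N_2$ on which $\alpha_1=\alpha_2$.*

We use Campanato's criterion [Cam]. Let $0<\vartheta<1$. If a function is within $Cr^{k+\vartheta}$ of a polynomial of degree at most $k$ on every small $r$-ball, then it is $C^{k,\vartheta}$.

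### Step 1: a generating function

Near a point and its image choose Darboux coordinates with
$$\alpha_1=dt_1-p_1\,dx_1,\qquad\alpha_2=dt_2+p_2\,dx_2 .$$
The linear symplectic group is transitive on pairs of transverse Lagrangians. So we may assume that $E^u=\{p_i=x_i\}$ and $E^s=\{p_i=-x_i\}$ at both origins. For $z$ near the origin of $N_1$, evaluate the following at $(z,Hz)$:
$$x(z)=(x_1,x_2),\qquad p(z)=(p_1,p_2),\qquad t(z)=t_1-t_2 .$$
These quantities are constant along the flow.

The local unstable leaves through $z$ and $Hz$ have the form
$$\{t_1=f_1(x_1),\ p_1=\nabla f_1\},\qquad\{t_2=-f_2(x_2),\ p_2=\nabla f_2\}.$$
Put $F_z(x)=f_1(x_1)+f_2(x_2)$, and define $G_z$ in the same way from the stable leaves. These are $C^2$ functions on a fixed small ball in $\mathbb R^{2m}$, with $D^2F_z$ close to $I$ and $D^2G_z$ close to $-I$. Along the local weak unstable leaf of $z$ we have $t=F_z(x)$ and $p=\nabla F_z(x)$. The same holds for $G_z$ along the weak stable leaf.

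Let $z,z'$ lie in a small disc $\mathcal D\subset\{t_1=0\}$. The weak unstable leaf of $z$ meets the weak stable leaf of $z'$ at a nearby point $z''$. At $x(z'')$ the convex function $F_z-G_{z'}$ vanishes together with its gradient. Therefore
$$\min(F_z-G_{z'})=0\qquad\text{for all }z,z'\in\mathcal D.\tag{4.1}$$
Since $t(z')=F_{z'}(x(z'))=G_{z'}(x(z'))$, it follows that
$$G_z(x(z'))\le t(z')\le F_z(x(z')).\tag{4.2}$$

Suppose $x(z)=x(z')$. Then (4.2) gives $t(z)=t(z')$. So $F_z-G_{z'}$ attains its minimum at this point, whence $p(z)=p(z')$ and $z=z'$. By invariance of domain, $x$ is a homeomorphism of $\mathcal D$ onto an open set $\Omega\subset\mathbb R^{2m}$.

Define $S$ on $\Omega$ by $S(x(z))=t(z)$, and index $F$ and $G$ by points of $\Omega$. By (4.2),
$$G_a\le S\le F_a,\quad\text{with equality at }a .$$
Hence $|S(a')-S(a)-p(a)\cdot(a'-a)|\le C|a'-a|^2$. So $S$ is locally $C^{1,1}$ and $p=\nabla S$. The graph of $H$ is locally
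$$\{p=\nabla S(x),\ t_1-t_2=S(x)\}.\tag{4.3}$$

The maps $\pi_i(x)=(x_i,\partial_{x_i}S)$ are injective and locally Lipschitz. Almost everywhere,
$$|\det d\pi_1|=|\det\partial_{x_1}\partial_{x_2}S|=|\det d\pi_2| .$$
By the area formula, $\pi_2\pi_1^{-1}$ preserves Lebesgue measure. This is the map induced by $H$ on transversals, and $H$ preserves time. Part (1) follows.

For part (2), it suffices by (4.3) to prove that $S$ is smooth.

### Step 2: $S$ is $C^2$

Let $\vartheta\in(0,1)$ be a Hölder exponent of $E^u$ and $E^s$. Fix $a_0\in\Omega$. Subtract one quadratic form from all the functions and change coordinates linearly, so that $D^2F_{a_0}(a_0)=I$ and $D^2G_{a_0}(a_0)=-I$. Because the $\pi_i$ are Lipschitz,
$$D^2F_a(x)=I+O(r^\vartheta),\qquad D^2G_a(x)=-I+O(r^\vartheta)$$
for $a,x$ within $O(r)$ of $a_0$.

Take $a,a'$ within $r$ of $a_0$, and put $h=a'-a$ and $q=\nabla S(a')-\nabla S(a)$. The minimum in (4.1) is attained within $O(r)$ of $a_0$. Computing it by Taylor expansion gives
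$$S(a)-S(a')+\nabla S(a')\cdot h+\tfrac12|h|^2-\tfrac14|q+h|^2=O(r^{2+\vartheta}).$$
Add the same identity with $a$ and $a'$ exchanged. The result is
$$|\nabla S(a')-\nabla S(a)|^2=|a'-a|^2+O(r^{2+\vartheta}).$$
By polarization, the vectors $v_i=r^{-1}(\nabla S(a_0+re_i)-\nabla S(a_0))$ form an almost orthonormal basis, and
$$\langle\nabla S(a)-\nabla S(a_0),v_i\rangle=\langle a-a_0,e_i\rangle+O(r^{1+\vartheta}).$$
So $\nabla S$ is within $O(r^{1+\vartheta})$ of an affine map on the $r$-ball. Hence $S\in C^{2,\vartheta}$.

### Step 3: the leaves

The sets $Z_a=\{\nabla S=\nabla F_a\}$ and $Z'_a=\{\nabla S=\nabla G_a\}$ are the images in $\Omega$ of the local weak leaves. They are closed topological $m$-dimensional submanifolds, on which $S=F_a$ and $S=G_a$ respectively.

By the implicit function theorem, the nonnegative forms $D^2(F_a-S)(a)$ and $D^2(S-G_a)(a)$ therefore have rank at most $m$. Their sum is positive definite. So both have rank $m$, and their kernels are complementary. By the implicit function theorem and invariance of domain, $Z_a$ and $Z'_a$ are $C^1$ submanifolds tangent to these kernels. The kernels depend continuously on $a$.

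### Step 4: $S$ is smooth

Fix $k\ge3$ and a point of $\Omega$, which we move to $0$. All choices below are locally uniform in this point. Choose linear coordinates $(u,s)\in\mathbb R^m\times\mathbb R^m$ with $T_0Z_0=\{s=0\}$ and $T_0Z'_0=\{u=0\}$. Subtract the affine part of $S$ at $0$ from all the functions. Let $P_0$ be the quadratic Taylor polynomial of $S$, and let $Q_r=[-r,r]^{2m}$.

We will choose small constants $\kappa\le\frac14$ and then $\omega$. The constants $c,C$ do not depend on them. Put $r_0=\omega^2$.

A rescaling $f\mapsto\lambda^{-2}f(\lambda\,\cdot)$ with $\lambda\le1$ does not increase derivatives of order at least $2$. By Steps 2 and 3, after such a rescaling we may assume on $Q_1$ that:

* $|D^2(S-P_0)|\le\omega$ and $|S-P_0|\le r_0^{k+1/2}$;
* for $a\in Q_{1/2}$, the leaves $Z_a$ and $Z_a'$ are graphs over $u$ and $s$ respectively, with slope at most $\omega$;
* for $a\in Q_{1/2}$, we have $\partial_s^2(F_a-P_0)\ge c$ and $\partial_u^2(P_0-G_a)\ge c$.

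**Claim.** *For $r_j=\kappa^jr_0$ there are polynomials $P_j$ of degree at most $k$ with $|S-P_j|\le r_j^{k+1/2}$ on $Q_{r_j}$. The coefficients of $P_{j+1}-P_j$ are at most $C(m,k)\,r_j^{1/2}$.*

Suppose $P_j$ is constructed. Write $r=r_j$, $E=r^{k+1/2}$ and $v=S-P_j$. The coefficients of $P_j-P_0$ are $O(\omega)$, so $|D^2v|\le C\omega$. Since $|v|\le E\le\omega r^2$ on $Q_r$, interpolation gives
$$|\nabla v|^2\le C\omega E\quad\text{on }Q_r.\tag{4.4}$$

*Along a leaf.* Let $a\in Q_{r/2}$ and write $Z_a=\{s=\sigma(u)\}$. For $u\in[-r,r]^m$ this graph stays in $Q_r$. The function $\Phi=F_a-P_j$ is uniformly convex in $s$, and its derivatives of orders $2,\dots,k+2$ are bounded by $C$. On $Z_a$ we have $\Phi=v$ and $\nabla\Phi=\nabla v$. By (4.4), $\Phi(u,\cdot)$ has an interior minimum near $\sigma(u)$, and
$$v(u,\sigma(u))=\min_s\Phi(u,s)+O(\omega E).$$
By the implicit function theorem, $u\mapsto\min_s\Phi(u,s)$ has derivatives of order $k+1$ bounded by $C$. Also $r^{k+1}\le\omega E$. So $v(u,\sigma(u))$ is within $C\omega E$ of a polynomial in $u$ of degree at most $k$. This polynomial is $O(E)$ on $[-r,r]^m$, so its gradient is $O(E/r)$. The same holds along $Z_a'$, with $u$ and $s$ exchanged.

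*Straightening the leaves.* For $a,a'\in Q_{r/2}$, the leaves $Z_a$ and $Z'_{a'}$ meet in $Q_r$, within $C|a-a'|$ of both points. Therefore
$$|v(a)-v(a')|\le CE\big(|a-a'|/r+\omega\big).$$
In $Q_r$ the leaves are within $C\omega r$ of planes parallel to the coordinate planes. Hence, on every slice $\{s=\text{const}\}$ or $\{u=\text{const}\}$ of $Q_{r/4}$, the function $v$ is within $C\omega E$ of a polynomial of degree at most $k$.

*Interpolation.* Let $I_u$ and $I_s$ interpolate by polynomials of degree at most $k$ in $u$ and in $s$, at fixed nodes rescaled to $[-r/4,r/4]^m$. Their sup-norms depend only on $m$ and $k$. On $Q_{r/4}$,
$$v-I_uI_sv=(v-I_uv)+I_u(v-I_sv)=O(\omega E).$$
The polynomial $I_uI_sv$ has degree at most $2k$, and its coefficients of degree $i$ are at most $C(m,k)Er^{-i}$. Let $T$ be its part of degree at most $k$. Then
$$|v-T|\le C(\omega+\kappa^{k+1})E\quad\text{on }Q_{\kappa r}.$$
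Choose $\kappa$ with $C\kappa^{1/2}\le\frac12$, and then $\omega$ small enough for the estimates above and for $C\omega\le\frac12\kappa^{k+1/2}$. Then $P_{j+1}=P_j+T$ satisfies the claim.

By Campanato's criterion $S\in C^{k,1/2}$ for every $k$. This proves Proposition 4.1. $\square$

### Proof of Theorem C

Part (1) is Proposition 4.1(1) applied to (2.3).

In part (2), the strong foliations satisfy the hypotheses of Proposition 4.1(2), and $H$ preserves them by their dynamical characterization. So the graph $\mathcal L$ of $H$ is a smooth closed manifold, carrying the smooth flow $\varphi^t=(\varphi_1^t,\varphi_2^t)$. The projection $\mathcal L\to N_1$ is a smooth homeomorphism. We must show that it has no critical points.

Fix a smooth positive density on $\mathcal L$. Let $j\ge0$ be the Jacobian of the projection with respect to contact volume, and let $J_t$ be the Jacobian of $\varphi^t$. Then
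$$j=(j\circ\varphi^t)\,J_t .$$
If $z,z'\in\mathcal L$ lie on one local stable leaf, their orbits converge exponentially in both factors. Hence $C^{-1}\le J_t(z')/J_t(z)\le C$ for $t\ge0$. Suppose also that $z$ is recurrent and $j(z)>0$. Letting $t\to\infty$ along return times gives
$$C^{-1}j(z)\le j(z')\le Cj(z).$$
Such $z$ are dense, by Sard's theorem and Poincaré recurrence. By continuity the inequality holds for all $z,z'$ on a local stable leaf.

The same holds for unstable leaves. So $\{j=0\}$ is saturated by both foliations and by the flow, and is therefore open. Its complement is dense, so it is empty.

By symmetry both projections are diffeomorphisms, and so is $H$. Since $\alpha_1=\alpha_2$ on $\mathcal L$, we get $H^*\alpha_2=\alpha_1$. $\square$

## 5. Proofs of Theorems A and D

### Proof of Theorem A

In both parts $\ell_{M'}\ge\ell_M$. For $x\in X'$ and $z\in X$ put
$$F_x(z)=\sup_{\gamma\in\Gamma}\big(d(z,\gamma o)-d'(x,\gamma o')\big).$$
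This is finite by Lemma 2.1. It is $1$-Lipschitz in each variable and invariant under the diagonal action of $\Gamma$.

*Each $F_x$ is a $(\log2)$-cone.* It is proper and bounded below, so it has a minimum point $c$. Since $K\le-1$, each function $\phi=e^{d(\cdot,p)}$ satisfies $\phi''\ge\phi$ weakly along geodesics. This inequality is preserved by positive multiples and suprema, so it holds for $e^{F_x}$. Starting from the minimum, we get $e^{F_x(z)}\ge e^{F_x(c)}\cosh d(c,z)$. Thus
$$d(c,z)-\log2\le F_x(z)-F_x(c)\le d(c,z).$$

*Condition (3.1) holds for $m=\log2$ and $b^2=1+\frac1n$.* We have $\sinh^2R=9n/16$, so
$$\cosh\rho=2e^{2R}<8\sinh^2R+4=\tfrac92n+4\le6.5\,n .$$
Since $b-1\le\frac1{2n}$ and $(9n+8)^{1/(2n)}\le26^{1/4}<2.26$,
$$\Lambda<e^{(b-1)\rho}\cosh\rho\le(9n+8)^{1/(2n)}\cdot6.5\,n<15\,n .$$
As $\theta=1/(16n^2)\le\frac1{64}$, we obtain $n\theta(1+\theta)\Lambda<\frac{15}{16}\cdot\frac{65}{64}<1$.

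Proposition 3.1 now gives an equivariant Lipschitz map $X'\to X$. It descends to a map $\psi:M'\to M$ inducing the marking.

*The map $\psi$ is surjective.* For closed manifolds it is a homotopy equivalence, hence onto.

In part (1), if one manifold has cusps then so does the other, since parabolic elements are the nontrivial elements of length zero. The map $\psi$ sends short essential loops to short essential loops, so it is proper. Each end is the product of a half-line and a closed aspherical manifold. The groups of the ends represent the conjugacy classes of maximal parabolic subgroups, once each [E]. These are the maximal subgroups on which the length vanishes, so they are the same for $M$ and $M'$. Thus $\psi$ is bijective on ends and a homotopy equivalence on each end. It has degree one modulo $2$, and is onto.

Part (2) now follows from Lemma 3.5. Part (1) follows from Lemma 3.5 and Theorem C(1). $\square$

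### Proof of Theorem D

Since $\Lambda\to0$ as $m\to0$, we can fix $m=m(n,b)$ satisfying (3.1). The covers $X$ and $X'$ have the same underlying manifold. We claim that, for $\varepsilon$ small in terms of $m$, the correspondence of Lemma 2.2 satisfies
$$|\beta(x)-\beta'(x)|\le m/2\qquad\text{for all }\beta\text{ and }x.\tag{5.1}$$

For $\beta$ centred at $\xi$, put $D_x(\xi)=\beta(x)-\beta'(x)$. By (2.2),
$$D_x(\xi)+D_x(\eta)=2(\xi|\eta)_x-2(\xi|\eta)'_x.\tag{5.2}$$
Let $p_\xi$ be the point at distance $L$ on the $g$-ray from $x$ to $\xi$. Then $(p_\xi|\xi)_x=L$. For $\varepsilon\le1$, the Morse lemma gives $(p_\xi|\xi)'_x\ge L/2-C$, with $C$ universal. The two Gromov products of $p_\xi$ and $p_\eta$ differ by at most $2\varepsilon L$. The triangle inequality for $e^{-(\cdot|\cdot)}$ therefore yields
$$\big|e^{-(\xi|\eta)_x}-e^{-(\xi|\eta)'_x}\big|\le2\varepsilon L+Ce^{-L/2}.$$
With $L=\varepsilon^{-1/2}$, this tends to zero uniformly as $\varepsilon\to0$.

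Complete any $\xi$ to a triple of boundary points making pairwise $g$-angles $2\pi/3$ at $x$. For each of the three pairs, $e^{-(\cdot|\cdot)_x}\ge\sin(\pi/3)$. So the right side of (5.2) is uniformly small for all three pairs. Solving for $D_x(\xi)$ gives (5.1).

Now put $F_x(z)=\sup_\beta(\beta(z)-\beta'(x))$. This family is equivariant and $1$-Lipschitz in $x$ for $d'$. By (5.1), $|F_x-d(x,\cdot)|\le m/2$, so $F_x$ is an $m$-cone with centre $x$.

The map $\psi$ of Proposition 3.1 is within distance $R$ of the identity. It is therefore properly homotopic to the identity, and onto. By symmetry we may assume $\operatorname{Vol}(g')\le\operatorname{Vol}(g)$. Lemma 3.5 then shows that $\psi$ is an isometry. $\square$

## 6. Generic rigidity: proof of Theorem B

By [O1, Cr] we may assume $n\ge3$. A competitor of a closed manifold has no parabolic elements, so it is closed too.

Fix closed manifolds $M,M'$ and an identification of their fundamental groups. Let $\mathcal P$ be the set of pairs $(g,g')$ of negatively curved metrics with the same marked length spectrum, with the $C^\infty$ topology.

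**Proposition 6.1.** *Let $(g,g')\in\mathcal P$. Suppose that for every smooth symmetric $2$-tensor $k$ on $M$ there are $t_j\downarrow0$ and $(g_j,g_j')\to(g,g')$ in $\mathcal P$ with $(g_j-g)/t_j\to k$ in $C^\infty$. Then $g$ and $g'$ are isometric.*

*Proof of Theorem B.* Let $(W_i)$ be a countable base of $\mathcal P$, and let $A_i$ be the projection of $W_i$ to the first factor. The set
$$\mathcal E=\bigcup_i\big(\overline{A_i}\setminus\operatorname{int}\overline{A_i}\big)$$
is meagre in the space of negatively curved metrics on $M$.

Suppose $(g,g')\in\mathcal P$ and $g\notin\mathcal E$. Then every neighbourhood of $(g,g')$ projects to a set that is dense near $g$. Take neighbourhoods shrinking to $(g,g')$. In the $j$-th one we can choose $t_j<1/j$ and a pair with $\|g_j-g-t_jk\|_{C^j}\le t_j^2$. By Proposition 6.1, $g$ and $g'$ are isometric.

There are countably many diffeomorphism types of $M'$ and countably many markings. The union of the corresponding sets $\mathcal E$ is meagre and contains every metric that is not rigid. $\square$

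### Setting and quoted results

Fix $(g,g')$ as in Proposition 6.1. By Theorem C(2), the conjugacy (2.3) identifies the two unit tangent bundles with a single smooth contact manifold $(N,\alpha)$. Denote its Reeb flow by $\varphi_t$ and the generator by $Y$.

There are two projections $\pi:N\to M$ and $\pi':N\to M'$. Their vertical bundles $\mathcal V,\mathcal V'$ are Lagrangian in $\ker\alpha$. A symmetric $2$-tensor $h$ on either base defines a function $\hat h(v)=h(v,v)$ on $N$.

Let $\Phi_t$ be the lift of the flow to $T^*N$. Let $E_u^*,E_s^*$ be the annihilators of the weak unstable and stable bundles. The annihilators $\mathcal V^\perp,\mathcal V'^\perp$ meet $E_u^*\cup E_s^*$ only in the zero section.

We use four known facts.

**(F1)** (Structural stability [LMM, GKL]; see also [BL, §6.2].) There are $\nu\in(0,1)$ and $l\in\mathbb N$ such that, for $h$ small in $C^l$, the marked lengths of $g+h$ are the integrals over closed $g$-geodesics of $1+\frac12\hat h+r$, where $\|r\|_{C^\nu}\le C\|h\|^2_{C^l}$. The same holds for $g'$.

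**(F2)** (Slice theorem [CDS, Theorem 2.1].) If $g_j'\to g'$ in $C^{L,1/2}$, with $L\ge2$, we can pull back by diffeomorphisms homotopic to the identity so that $g_j'-g'$ is $g'$-divergence-free and still tends to $0$ in $C^{L,1/2}$.

**(F3)** ([DZ, Proposition 3.3], [Gu].) Let $R_\pm$ be the regular parts at $\lambda=0$ of the meromorphic continuations of $f\mapsto\int_0^\infty e^{-\lambda t}f\circ\varphi_{\mp t}\,dt$. Write $\bar f$ for the mean of $f$, and put $\Pi f=R_+f+R_-f+\bar f$. Then:

* $YR_+f=f-\bar f$.
* $\Pi:C^\nu\to H^{-1}$ is bounded. By Livšic's theorem, it kills Hölder functions whose integrals over all closed orbits vanish.
* $R_\pm$ extend, sequentially continuously, to distributions with wavefront set in a fixed closed cone disjoint from $E^*_u\cup E_s^*$. For such $f$,
$$\operatorname{WF}(R_\pm f)\subset E_u^*\cup E_s^*\cup\bigcup_{\pm t\ge0}\Phi_t(\operatorname{WF}f).\tag{6.1}$$

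**(F4)** ([GL, §3.2], using [CS].) For $g'$-divergence-free tensors $h'$ on $M'$, we have $\|h'\|_{H^{-2}}\le C\|\Pi\hat h'\|_{H^{-1}}$.

### Proof of Proposition 6.1

**Step 1.** *For every $C^1$ tensor $k$ on $M$ there is a tensor $k'\in H^{-2}(M')$ with $\Pi\hat k=\Pi\hat k'$.*

First let $k$ be smooth. Choose an integer $s$ with $H^s\subset C^l$. Put $h_j=g_j-g$ and $h_j'=g_j'-g'$. By (F2) we may assume that $h_j'$ is divergence-free and tends to $0$ in $H^{2s+2}$. Interpolation gives
$$\|h_j'\|_{C^l}^2\le C\|h_j'\|_{H^{-2}}\|h_j'\|_{H^{2s+2}}=o\big(\|h_j'\|_{H^{-2}}\big).$$
Since $g_j$ and $g_j'$ have the same marked length spectrum, (F1) and (F3) give
$$\|\Pi\hat h_j-\Pi\hat h_j'\|_{H^{-1}}=O(t_j^2)+o\big(\|h_j'\|_{H^{-2}}\big).\tag{6.2}$$
By (F4), $\limsup\|h_j'/t_j\|_{H^{-2}}\le C\|k\|_{C^1}$, with $C$ independent of $k$.

Let $k'$ be a weak subsequential limit of $h_j'/t_j$. Pullback by $\pi'$ is sequentially continuous into distributions with wavefront set in $\mathcal V'^\perp$. Dividing (6.2) by $t_j$ therefore gives
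$$\Pi\hat k=\Pi\hat k',\qquad\|k'\|_{H^{-2}}\le C\|k\|_{C^1}.$$
Approximation and a second weak limit extend this to all $k\in C^1$.

**Step 2.** *For every $v\in N$ and $Z\in\mathcal V(v)$ there is a time $t$ with $d\varphi_tZ\in\mathcal V'$.*

Suppose not, and let $\zeta=d\alpha(Z,\cdot)\neq0$. Since $\mathcal V'$ is Lagrangian, the orbit $\Phi_t\zeta$ avoids $\mathcal V'^\perp$. By Step 1 and (6.1),
$$\Phi_t\zeta\notin\operatorname{WF}(\Pi\hat k)\qquad\text{for all }t\text{ and all }k\in C^1.\tag{6.3}$$
Since $g$ has no conjugate points, $\Phi_t\zeta\in\mathcal V^\perp$ only for $t=0$. We can write $\zeta=d\pi^{*}\langle e,\cdot\rangle$ with $e\perp v$, and scale $Z$ so that $|e|=1$.

Take small $\delta,T>0$. Let $x=\pi(v)$ and $x_0=\exp_x(\delta e)$. Set
$$k=fg,\qquad f=\big(\delta^2-d(\cdot,x_0)^2\big)_+^2,\qquad J=\int_{-T}^T\hat k\circ\varphi_t\,dt .$$
For $|t|\le T$, the geodesic of $v$ meets $\operatorname{supp}f$ only at $x$. There $\operatorname{WF}(f)$ is spanned by $\langle e,\cdot\rangle$. So over $v$ we have $\operatorname{WF}(J)\subset\mathbb R\zeta$.

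Since $\operatorname{WF}(\hat k)\subset\mathcal V^\perp$, (6.1) shows that $R_+\hat k$ is microlocally smooth at $\Phi_{-T}\zeta$, and that $R_-\hat k$ is microlocally smooth at $\Phi_T\zeta$. By (6.3), $R_+\hat k$ is then microlocally smooth at $\Phi_T\zeta$ as well. Now
$$J=(R_+\hat k)\circ\varphi_T-(R_+\hat k)\circ\varphi_{-T}+\text{const},$$
so $\zeta\notin\operatorname{WF}(J)$. As $J$ is real, also $-\zeta\notin\operatorname{WF}(J)$. Thus $J$ is smooth near $v$.

Let $v_\sigma$ be the parallel translate of $v$ to $\exp_x(\sigma e)$. For small $\sigma\le0$ we have $J(v_\sigma)=0$, by convexity of the distance. For small $\sigma>0$, the geodesic of $v_\sigma$ spends time at least $c\sqrt\sigma$ in $\{f\ge c\sigma^2\}$. So $J(v_\sigma)\ge c^2\sigma^{5/2}$. A smooth function vanishing for $\sigma\le0$ vanishes to infinite order at $0$, so this is a contradiction.

**Step 3.** *There is a smooth function $\tau$ on $N$ with $d\varphi_{\tau(v)}\mathcal V(v)=\mathcal V'$.*

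The Lagrangian $\mathcal V(v)$ defines a normal Jacobi tensor $\mathcal J(v,t)$ along the $g'$-geodesic of $v$. Its kernel consists of the $Z$ with $d\varphi_tZ\in\mathcal V'$. The singular times of a Lagrangian Jacobi tensor are isolated.

By Step 2, $\mathcal V(v)$ is a countable union of these kernels, so one of them is the whole space. Thus $\mathcal J(v,\tau)=0$ for some $\tau=\tau(v)$. This is the only singular time, because $g'$ has no conjugate points.

Near $(v,\tau(v))$ the matrix $\mathcal J\dot{\mathcal J}^{-1}$ is smooth and symmetric. It vanishes at that point, with $t$-derivative $I$. For nearby vectors its eigenvalues therefore change sign at nearby times, so $\tau$ is continuous. The implicit function theorem, applied to $\operatorname{tr}(\mathcal J\dot{\mathcal J}^{-1})=0$, shows that $\tau$ is smooth.

**Step 4.** *Construction of the isometry.*

Let $\Psi(v)=\varphi_{\tau(v)}v$, viewed as a $g'$-unit vector, and let $\chi=\pi'\circ\Psi$. By Step 3,
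$$d\chi(Z)=d\tau(Z)\,\Psi(v)\quad\text{for }Z\in\mathcal V(v),\qquad d\chi(Y)=(1+Y\tau)\,\Psi(v).\tag{6.4}$$

Suppose that $d\tau\ne0$ somewhere on a fibre $S_xM$. Nearby, $\chi|_{S_xM}$ has constant rank one, so it maps onto an embedded curve with unit tangent $\Psi$. On a local level set of $\tau$ in $S_xM$, the point $\chi$ is constant. Hence $\Psi$ is constant there, and so is $v=\varphi_{-\tau}\Psi(v)$. This is impossible, because the level set has dimension $n-2\ge1$.

So $\tau$ and $\chi$ are constant on fibres and descend to $M$. The second identity in (6.4) becomes
$$|d\chi(v)|_{g'}=|1+d\tau(v)|\qquad\text{for all }g\text{-unit vectors }v .$$
The left side is even in $v$, so $d\tau=0$. Thus $\chi:M\to M'$ is a local isometry. It lifts to an equivariant local isometry $X\to X'$, which is an isometry. $\square$
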